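\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\hF}{\widehat F}
\newcommand{\hm}{\widehat\mu}
\newcommand{\np}[1]{\lVert #1\rVert_{\psi}}
\DeclareMathOperator{\Var}{Var}

\title[Power-law superconcentration for directed polymers]{Power-Law Superconcentration for Directed Polymers in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free energy of a directed polymer of length $n$ in an i.i.d.\ environment on $\Z^{d+1}$ lies within $n^{1/2-\varepsilon}$ of its limit shape, with exponential tails, where $\varepsilon>0$ depends only on $d$. Thus the fluctuation exponent is strictly less than $1/2$. The result holds in every dimension and every interior direction, at positive and at zero temperature, for every weight distribution with an exponential moment. It needs neither exact solvability nor curvature of the limit shape. The main step shows that a variance growing linearly over many scales would make the free energy nearly a sum of independent terms, and that such a sum is incompatible with the exchange of intersecting optimal paths.
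\end{abstract}

\maketitle

\section{Introduction}
A basic prediction of the Kardar--Parisi--Zhang (KPZ) theory is that optimization over paths suppresses fluctuations by a power of the system size. The weight of one path of length $n$ fluctuates on the scale $n^{1/2}$. The free energy of all paths should fluctuate on a scale $n^{\chi}$ with $\chi<1/2$, whatever the weight distribution. In dimension $1+1$ the predicted value is $\chi=1/3$. In higher dimensions the value is unknown.

For solvable planar models the prediction is now a theorem in a strong form. Sepp\"al\"ainen \cite{Sep12} obtained the exponent $1/3$ for the log-gamma polymer, and Zhang \cite{Zha25} proved that its free energy converges to the directed landscape of \cite{DOV22}. Comparison with this model gives Tracy--Widom limits for other weights when the disorder vanishes with $n$ \cite{KQ18,Ran23}. These results depend on identities that are special to the plane and to inverse-gamma weights.

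For general weights at a fixed temperature, far less is known. Martingale methods bound the variance by $Cn$ \cite{Kes93,Piz97}. Benjamini, Kalai and Schramm \cite{BKS03} improved this to $Cn/\log n$ in first passage percolation, and \cite{BR08,DHS15} widened the class of weights. The logarithmic gain was carried over to directed last passage percolation by Chatterjee \cite{Cha08} and Graham \cite{Gra12}, and to polymers by Alexander and Zygouras \cite{AZ13}. The multi-scale program of Basu, Sidoravicius and Sly, begun in \cite{BSS23}, addresses a power saving for planar continuum models with rotational symmetry, where the limit shape is a disc. For lattice polymers with general weights, we know of no bound in the literature better than $n/\log n$.

In this paper we prove that $\chi<1/2$ for these polymers in all dimensions. The same power saving holds for the difference between the mean free energy and the limit shape.

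The central argument is as follows. Cut time into $q$ pieces, and suppose that the variance of each piece is at most $1$ whatever the environment outside it. The total variance is then at most $q$. If it is close to $q$, the free energy is close to a sum of independent contributions of the pieces, and so is nearly Gaussian. Now translate a stretch of the environment by a vector that changes these contributions by a small but definite amount. The two free energies are strongly correlated, so the van den Berg--Kesten--Reimer inequality forces their optimal paths to meet. If the paths meet twice, they can be exchanged between the meetings. This contradicts the definite change in the contributions of the middle pieces. Hence the variance is at most $(1-\delta)q$.

To find a translation that suits many pieces at once, we need $q$ to be a power of the logarithm of the number of possible translations. On its own this loses an iterated logarithm in the exponent. We remove the loss by a second induction on scales. At each step, the model is compared from both sides with a regularized model in which the number of relevant translations does not depend on the scale.

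Several ingredients are borrowed. The treatment of the mean follows Alexander's convex hull method \cite{Ale97}. Our substitute for curvature is a dual form of Caffarelli's centered sections \cite{Caf96}. The selection of a scale by entropy is in the spirit of \cite{Tao16}. The absence of a linear part, which drives the proof, is related to the black noise property of the directed landscape \cite{HP24}.

\subsection{Directed polymers}
Fix $d\ge1$. Let $\{\omega_u\}_{u\in\Z^{d+1}}$ be i.i.d.\ random variables with
\begin{equation}\label{moment}
\E e^{\lambda|\omega_0|}<\infty\qquad\text{for some }\lambda>0.
\end{equation}
For $u\le v$ coordinatewise, let $\Pi[u\to v]$ be the set of lattice paths from $u$ to $v$ whose steps are standard basis vectors.

\begin{define}[Free energy]
Throughout, $H$ denotes either of the two functions
\begin{equation}\label{defH}
H(u,v)=\log\sum_{\pi\in\Pi[u\to v]}\ \prod_{w\in\pi\setminus\{u\}}e^{\omega_w},
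\qquad
H(u,v)=\max_{\pi\in\Pi[u\to v]}\ \sum_{w\in\pi\setminus\{u\}}\omega_w .
\end{equation}
We put $H(u,v)=-\infty$ unless $u\le v$. The point-to-line free energy $H^{\mathrm{line}}_n$ is $\log\sum_{|u|_1=n}e^{H(0,u)}$ in the first case and $\max_{|u|_1=n}H(0,u)$ in the second.
\end{define}

The inverse temperature is absorbed into $\omega$, and the second function is the zero-temperature model. The log-gamma polymer is the case where $d=1$ and $e^{\omega_0}$ is inverse-gamma.

\begin{define}[Limit shape]
For $u\in\Z_{\ge0}^{d+1}$, let $\Lambda(u)=\lim_k k^{-1}\E H(0,ku)=\sup_k k^{-1}\E H(0,ku)$. We extend $\Lambda$ to $\R_{\ge0}^{d+1}$ as the least concave homogeneous function with these values.
\end{define}

The limit exists by superadditivity. A union bound over paths gives $|\Lambda(u)|\le C|u|_1$.

\subsection{Main Results}
\begin{thm}[Point-to-point free energy]\label{main}
For every $d\ge1$ there is $\varepsilon=\varepsilon(d)>0$ with the following property. For every weight distribution satisfying \eqref{moment} and every $\kappa>0$, there is $C$ such that
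\[
\PP\big(|H(0,u)-\Lambda(u)|\ge t\,n^{1/2-\varepsilon}\big)\le Ce^{-t/C}
\]
for all $n\ge1$, $t\ge0$ and $u\in\Z^{d+1}$ with $|u|_1=n$ and $\min_iu_i\ge\kappa n$. In particular,
\[
\Var H(0,u)\le C'n^{1-2\varepsilon},\qquad 0\le\Lambda(u)-\E H(0,u)\le C'n^{1/2-\varepsilon}.
\]
\end{thm}

\begin{thm}[Point-to-line free energy]\label{mainline}
Let $\Lambda_*=\Lambda(1,\dots,1)/(d+1)$. Under \eqref{moment}, and with the same $\varepsilon$, there is $C$ such that for all $n\ge1$ and $t\ge0$,
\[
\PP\big(|H^{\mathrm{line}}_n-n\Lambda_*|\ge t\,n^{1/2-\varepsilon}\big)\le Ce^{-t/C}.
\]
\end{thm}

\begin{rmk}
Some restriction on the direction is necessary in Theorem \ref{main}, since $H$ is a sum of i.i.d.\ variables along an axis. The $\varepsilon$ given by the proof is very small, and we do not determine $\chi$. The proof uses directedness, so undirected first passage percolation is not covered.
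\end{rmk}

\subsection{Organization of the paper}
Section \ref{s2} collects estimates on the scale $n^{1/2}$. Section \ref{s3} introduces an auxiliary model with jumps and deduces the main results from a theorem about it. Sections \ref{s4} and \ref{s5} prove that theorem by induction, assuming Proposition \ref{key}. Section \ref{s6} proves Proposition \ref{key} by the exchange argument described above.

\subsection{Notations}
We write $\one=(1,\dots,1)\in\Z^{d+1}$ and $\np{X}=\inf\{\lambda>0:\E e^{|X|/\lambda}\le2\}$. We use freely that $\E|X|\le\np X$, that a constant $c$ has norm at most $2|c|$, and that a maximum of $k$ variables has norm at most $C\log(k+1)$ times their largest norm. In Sections \ref{s2} and \ref{s3}, constants $c,C$ may depend on $d$, $\kappa$ and the weight distribution. In Sections \ref{s4}--\ref{s6} they depend only on $d$.

\section{Basic properties of the free energy}\label{s2}

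\subsection{Diffusive bounds}
The next estimates are of a standard type. We include the proof because we need them up to the boundary of the orthant.

\begin{lemma}\label{crude}
For $n\ge2$ and $u\in\Z^{d+1}_{\ge0}$ with $|u|_1\le n$,
\begin{gather}
\PP(|H(0,u)-\E H(0,u)|\ge t)\le2\exp\Big(-c\min\Big\{\frac{t^2}{n\log^2n},\frac t{\log n}\Big\}\Big),\label{bern}\\
0\le\Lambda(u)-\E H(0,u)\le C\sqrt n\log^2n.\label{deficit}
\end{gather}
For $u,u'\in\R^{d+1}_{\ge0}$ with $|u|_1\le n$ and $|u-u'|_\infty\le1$,
\begin{equation}\label{modulus}
|\Lambda(u)-\Lambda(u')|\le C\sqrt n\log^2n.
\end{equation}
\end{lemma}

\begin{proof}
Let $M_j=\max\{|\omega_w|:w\ge0,\ |w|_1=j\}$, so that $\np{M_j}\le C\log n$ for $j\le n+1$. Reveal the levels $|w|_1=j$ in order. The $j$th martingale difference of $H(0,u)$ is bounded by $M_j+\E M_j$, and $M_j$ is independent of the earlier levels. Bernstein's inequality gives \eqref{bern}.

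For $m\ge2$, let $g$ be the concave envelope of $z\mapsto\E H(0,z)$ on the simplex $|z|_1=m$. Cut paths of length $km$ at the multiples of $m$. There are at most $(m+1)^{dk}$ choices of the cut points. For each choice, the $k$ free energies are independent, and after centering they have norm at most $C\sqrt m\log m$. Summing exponential moments over the choices gives $\E H(0,kz)\le k(g(z)+C\sqrt m\log^2m)$ whenever $kz$ is a lattice point. So $\Lambda\le g+C\sqrt m\log^2m$ at rational points of the simplex.

Given $u$ with $|u|_1=n$ large, take $m=\lfloor n/(2d+2)\rfloor$. There are $d+1$ lattice points $z_i$ of the simplex and numbers $t_i\ge0$ with $u=\sum t_iz_i$ and $\sum t_i\E H(0,z_i)\ge\Lambda(u)-C\sqrt n\log^2n$. Concatenate $\lfloor t_i\rfloor$ copies of each $z_i$. The remainder $u^*=\sum(t_i-\lfloor t_i\rfloor)z_i$ is a lattice point with $|u^*|_1\le n/2$, and $\Lambda(u^*)\ge\sum(t_i-\lfloor t_i\rfloor)\E H(0,z_i)$. Hence
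\[
\Lambda(u)-\E H(0,u)\le C\sqrt n\log^2n+\Lambda(u^*)-\E H(0,u^*).
\]
Iteration proves \eqref{deficit}.

Finally, let $e$ be a basis vector. Consider the paths from $0$ to $u+e$ whose $j$th step is $e$. Delete level $j$ and translate the later levels by $-e$. This shows that their free energy is at most $M_j$ plus a copy of $H(0,u)$. Taking the maximum over $j$ and using \eqref{bern}, we get $\E H(0,u+e)\le\E H(0,u)+C\sqrt n\log^2n$. By \eqref{deficit} the same bound holds for $\Lambda$. Superadditivity gives $\Lambda(u+w)\ge\Lambda(u)-C|w|_1$ for real $u,w\ge0$. The two points in \eqref{modulus} lie between some lattice point $u^-\ge0$ and $u^-+2\cdot\one$, so \eqref{modulus} follows.
\end{proof}

\subsection{Witness sets}
At zero temperature, one path certifies a lower bound on $H$. The following sets play that role at either temperature. For $u\le v$ with $|v-u|_1=b$, put $\zeta=(d+2)\log(b+1)$ and
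\[
\mathcal W(u,v)=\{w\ne u:\ H(u,w)+H(w,v)\ge H(u,v)-\zeta\}.
\]

\begin{lemma}\label{witness}
\textup{(i)} Changing the weights outside $\mathcal W(u,v)$ decreases $H(u,v)$ by at most $\log2$.

\textup{(ii)} If $|v'-u'|_1=b$ and $\mathcal W(u,v)\cap\mathcal W(u',v')\ne\emptyset$, then
\[
H(u,v')+H(u',v)\ge H(u,v)+H(u',v')-2\zeta.
\]
\end{lemma}

\begin{proof}
At zero temperature $\mathcal W(u,v)\cup\{u\}$ contains an optimal path. At positive temperature, the paths that leave this set carry a fraction at most $(b+1)^{d+1}e^{-\zeta}\le1/2$ of the partition function. This proves (i). For (ii), apply superadditivity at a common vertex.
\end{proof}

We will combine Lemma \ref{witness} with the van den Berg--Kesten--Reimer inequality \cite{BK85,Rei00}, in the form for infinite product spaces proved in \cite{AGH18}.

\begin{thm}\label{BKR}
Let $\mathcal A,\mathcal B$ be Borel events for a countable family of independent real random variables. Let $\mathcal A\,\square\,\mathcal B$ consist of the configurations $\omega$ for which there are disjoint finite index sets $I,I'$ such that every configuration equal to $\omega$ on $I$ lies in $\mathcal A$, and every configuration equal to $\omega$ on $I'$ lies in $\mathcal B$. Then $\PP(\mathcal A\,\square\,\mathcal B)\le\PP(\mathcal A)\PP(\mathcal B)$.
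\end{thm}

\section{From the polymer to a last passage model with jumps}\label{s3}
Our induction runs over all directions at once, and its conclusion is false for $H$ along the axes. We therefore allow paths to jump sideways at a sparse set of times.

\subsection{Layers and jumps}
Write a point $(u_0,\dots,u_d)$ as $(t,x)$, with time $t=\sum_iu_i$ and position $x=(u_1,\dots,u_d)$. The possible velocities form the simplex $\Sigma=\{x\in\R^d_{\ge0}:|x|_1\le1\}$. Fix a large integer $b$. For $j\in\Z$, the $j$th \emph{layer} consists of the vertices with time in $((j-1)b,jb]$. For $p,p'\in\Z^d$, let $H_j(p,p')=H(((j-1)b,p),(jb,p'))$.

\begin{define}
For $x,y\in\R^d$ and integers $s<t$, set
\begin{align}
w_j(x,y)&=\sup_{p,p'\in\Z^d}\big\{H_j(p,p')-|x-p|_2^2-|y-p'|_2^2\big\},\label{defw}\\
F_{s,t}(x,y)&=\sup\Big\{\sum_{j=s+1}^tw_j(x_{j-1},x_j):\ x_j\in\R^d,\ x_s=x,\ x_t=y\Big\}.\label{defF}
\end{align}
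Write $F_s=F_{0,s}$, and for $v\in\R^d$ put
\begin{equation}\label{defmu}
\mu(v)=\lim_{s\to\infty}\frac1s\inf_x\E F_s(x,x+sv)=\sup_{s\ge1}\frac1s\inf_x\E F_s(x,x+sv).
\end{equation}
\end{define}

The limit exists by superadditivity. Note that $F_s(x,y)+|x|_2^2+|y|_2^2$ is convex in $(x,y)$.

\begin{lemma}\label{base}
The function $\mu$ is finite and concave, and $\mu(v)/|v|_2\to-\infty$ as $|v|_2\to\infty$. For all $s\ge1$ and $x,v\in\R^d$,
\[
\np{F_s(x,x+sv)-s\mu(v)}\le Cs\sqrt b\log^3b.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{crude}, $\np{H_j(p,p+z)-\Lambda(b,z)}\le A_0:=C\sqrt b\log^2b$ for $z\in b\Sigma\cap\Z^d$. Put
\[
\gamma(v)=\sup_{z\in b\Sigma}\big\{\Lambda(b,z)-\tfrac12|v-z|_2^2\big\}.
\]
Each point $(b,z)$ with $z\in b\Sigma$ is an average of lattice points at time $b$, obtained by rounding its $d+1$ original coordinates up or down. By \eqref{modulus}, restricting the supremum to lattice points $z$ therefore loses at most $CA_0$. For given $z$, a suitable $p\in\Z^d$ makes the penalty in \eqref{defw}, with $y=x+v$ and $p'=p+z$, at most $\frac12|v-z|_2^2+C$. Hence $\np{(\gamma(v)-w_j(x,x+v))_+}\le CA_0$. Following the straight line gives $\np{(s\gamma(v)-F_s(x,x+sv))_+}\le CsA_0$.

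For the upper bound, optimize over the $x_j$ first. This gives
\begin{equation}\label{reduced}
F_s(x,y)=\sup_{p_j,z_j}\Big\{\sum_{j=1}^sH_j(p_j,p_j+z_j)-|q_0|_2^2-\frac12\sum_{j=1}^{s-1}|q_j|_2^2-|q_s|_2^2\Big\},
\end{equation}
where the \emph{jumps} are $q_0=p_1-x$, $q_j=p_{j+1}-p_j-z_j$ and $q_s=y-p_s-z_s$. Let $y=x+sv$, let $\bar z$ be the average of the $z_j$, and let $\bar q=v-\bar z$. Since $\sum q_j=s\bar q$, the penalty in \eqref{reduced} equals
\[
\frac s2|\bar q|_2^2+|q_0-\bar q/2|_2^2+\frac12\sum_{j=1}^{s-1}|q_j-\bar q|_2^2+|q_s-\bar q/2|_2^2 .
\]
By concavity, $\sum\Lambda(b,z_j)-\frac s2|\bar q|_2^2\le s\gamma(v)$. We sum exponential moments over $q_0,\dots,q_{s-1}$ and $z_1,\dots,z_s$, using independence of the layers. The result is
\[
\E\exp\big((F_s(x,x+sv)-s\gamma(v))/A_0\big)\le b^{Cs}.
\]
Thus $\np{F_s(x,x+sv)-s\gamma(v)}\le CsA_0\log b$, and so $|\mu-\gamma|\le CA_0\log b$. This proves the estimate and the decay of $\mu$. Superadditivity makes $\mu$ midpoint concave. It is locally bounded, hence concave.
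\end{proof}

In particular $F_s$ is almost surely finite and continuous. The following theorem is proved in Sections \ref{s4}--\ref{s6}.

\begin{thm}\label{layers}
There is $a\in[2/5,1/2)$, depending only on $d$, such that for all sufficiently large $b$, all $1\le s\le b^{1/4}$ and all $x,v\in\R^d$,
\begin{equation}\label{hyp}
\np{F_s(x,x+sv)-s\mu(v)}\le\sigma(s):=s^a\sqrt b\log^4b.
\end{equation}
\end{thm}

\subsection{Removing the jumps}
We now deduce the main results. We may assume that $\kappa\le1/(d+2)$ and that $n$ is large. Set
\[
\varepsilon=\frac{1/2-a}{300},\quad N=\lfloor n^{1/100}\rfloor,\quad r=\lceil n^{1/3}\rceil,\quad b=\lfloor n/N\rfloor-3(d+1)r,\quad E=n^{1/2-2\varepsilon}.
\]
Then $\sigma(N)\log n\le E$ and $Nrn^{1/10}=o(E)$. Call an event \emph{likely} if it fails with probability at most $C\exp(-n^{1/20})$. Call $y\in\R^d$ \emph{interior} if the $d+1$ original coordinates of $(Nb,y)$ are all at least $\kappa n/4$.

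If $\bar x,\bar y$ are lattice points within $\ell^\infty$ distance $1$ of $x,y$, then cutting paths at the ends of the layers gives
\begin{equation}\label{HleF}
H((0,\bar x),(sb,\bar y))\le F_s(x,y)+sd\log(b+1)+2d.
\end{equation}
In the other direction, jumps can be realized by inserting fresh environment between the layers.

\begin{lemma}\label{insert}
Let $y$ be interior, and let $\bar y\in\Z^d$ satisfy $|\bar y-y|_\infty\le1$. Put $u'=(Nb,\bar y)+(N+1)r\one$. There is a coupling of $H(0,u')$ and $F_N(0,y)$ under which $H(0,u')\ge F_N(0,y)-E$ is likely. Moreover,
\begin{equation}\label{shapes}
|N\mu(y/N)-\Lambda(Nb,y)|\le CE.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{crude}, it is likely that $H_j(p,p+z)\le\Lambda(b,z)+n^{0.6}+|p|_2/n$ for all $1\le j\le N$ and all $p,z$. The function $\Lambda$ has a linear majorant of bounded slope that touches it at $(Nb,y)$. Also $|p_j|_2\le n+\sum_i|q_i|_2$. So on this event each term in the supremum \eqref{reduced} for $F_N(0,y)$ is at most
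\[
\Lambda(Nb,y)+2n^{0.61}-\tfrac14\textstyle\sum_j|q_j|_2^2.
\]
By \eqref{HleF} and Lemma \ref{crude}, $F_N(0,y)\ge\Lambda(Nb,y)-n^{0.61}$ is likely. Hence it is likely that a choice within $1$ of optimal has $|q_j|_1\le Cn^{0.305}\le r-d$ for all $j$.

Build a new i.i.d.\ environment by translating layer $j$ by $jr\one$, for $1\le j\le N$, and filling all other sites with independent weights. There are $N+1$ gaps of duration $(d+1)r$. In each gap a directed path can realize the required jump, the last one being adjusted to end at $u'$. It is likely that all weights between $0$ and $u'$ are at most $n^{1/10}$ in absolute value. These connections then cost at most $CNrn^{1/10}$, which proves the first claim.

Both variables have second moments bounded by a power of $n$. Taking expectations gives $\E F_N(0,y)\le\Lambda(u')+2E\le\Lambda(Nb,y)+3E$. With \eqref{hyp}, this is the upper bound on $\mu$ in \eqref{shapes}. The lower bound follows by letting $s\to\infty$ in \eqref{HleF} and using \eqref{deficit}.
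\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainline}]
For $t\ge n^{3\varepsilon}$ both claims follow from \eqref{bern} and \eqref{deficit}, with a union bound over endpoints for $H^{\mathrm{line}}_n$. For $t<n^{3\varepsilon}$ we may discard the complements of likely events. In particular we may assume that $|\omega_w|\le n^{1/10}$ for $|w|_1\le n$.

Let $u$ be as in Theorem \ref{main}. Every lattice point $(Nb,y)\le u$ is within distance $CNr$ of $u$. Such a $y$ is interior, and $|N\mu(y/N)-\Lambda(u)|\le CE$ by \eqref{shapes}. By \eqref{HleF}, $H(0,u)\le\max_yF_N(0,y)+E$, the maximum being over these points. Theorem \ref{layers} gives the upper tail. For the lower tail, choose such a point with $u'=(Nb,y)+(N+1)r\one\le u$. Then $H(0,u)\ge H(0,u')-E$, and we apply Lemma \ref{insert} and Theorem \ref{layers}.

The lower tail in Theorem \ref{mainline} follows by taking $u$ next to the diagonal. For the upper tail, let $(Nb,y_0)$ lie on the diagonal. By symmetry and concavity, $\Lambda(Nb,\cdot)$ attains its maximum $Nb\Lambda_*$ at $y_0$. For every $y\in Nb\Sigma$, the midpoint of $y$ and $y_0$ is interior. Concavity of $\mu$ and \eqref{shapes} give
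\[
N\mu(y/N)\le2N\mu\big((y+y_0)/2N\big)-N\mu(y_0/N)\le n\Lambda_*+CE.
\]
Since $H^{\mathrm{line}}_n\le\max_{y\in Nb\Sigma\cap\Z^d}F_N(0,y)+E$, Theorem \ref{layers} finishes the proof.
\end{proof}

\section{Change of coordinates and regularization}\label{s4}
We begin the proof of Theorem \ref{layers}. Constants are chosen in the following order. First fix an integer $L$ with
\begin{equation}\label{defL}
((d+3)/L)^{2/5}\le1/8.
\end{equation}
Next take an integer $K\ge2^{10}$, sufficiently large in terms of $d$, and define $a$ by $K^{1/2-a}=2$. Until the last step we use only that $a\in[2/5,1/2]$. Finally take $b$ large in terms of $K$ and the weight distribution.

Lemma \ref{base} gives \eqref{hyp} for $s\le K^{20}$. \emph{For the rest of the paper we fix $N$ with $K^{20}<N\le b^{1/4}$, assume \eqref{hyp} for all $s<N$, and put $T=\lceil N/K\rceil$.} Our goal is \eqref{hyp} for $s=N$.

\subsection{A norm adapted to the limit shape}
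We know nothing about the curvature of $\mu$, which may have corners or flat pieces. Concavity alone provides a usable transversal scale.

\begin{lemma}\label{section}
For $v\in\R^d$ and $h>0$ there are $\theta\in\R^d$ and a norm $|\cdot|_*$, induced by an inner product, such that $\phi(z)=\mu(v+z)-\mu(v)-\theta\cdot z$ satisfies
\[
\phi(z)\le h-|z|_*\ \text{ for all }z,\qquad \phi(z)\ge-d|z|_*\ \text{ if }|z|_*<h/(2d).
\]
\end{lemma}

\begin{proof}
The function $\Psi(\vartheta)=\sup_z\{\mu(v+z)-\mu(v)-\vartheta\cdot z\}$ is finite, convex and nonnegative. It vanishes at any supergradient $\theta_0$ of $\mu$ at $v$. So $P=\{\Psi\le h\}$ is a convex set with nonempty interior, and it is compact because $\mu$ is finite. John's theorem gives a centered ellipsoid $\mathcal E$ and a point $\theta$ with $\theta+\mathcal E\subset P\subset\theta+d\mathcal E$. Let $|z|_*=\max_{\vartheta\in\mathcal E}\vartheta\cdot z$. The first inclusion is the upper bound.

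Let $|z|_*<h/(2d)$, and let $\theta_1$ be a supergradient of $\mu$ at $v+z$. Then
\[
0\le\Psi(\theta_1)=\mu(v+z)-\mu(v)-\theta_1\cdot z\le(\theta_0-\theta_1)\cdot z.
\]
Suppose that $\Psi(\theta_1)>h$. Then $\theta_2=\theta_0+h(\theta_1-\theta_0)/\Psi(\theta_1)$ lies in $P$, and $h\le(\theta_0-\theta_2)\cdot z\le2d|z|_*$, a contradiction. So $\theta_1\in P$, and $\phi(z)\ge(\theta_1-\theta)\cdot z\ge-d|z|_*$.
\end{proof}

\begin{define}[Frame]
Given $o,v\in\R^d$, apply Lemma \ref{section} with $h=\sigma(T)/T$. The \emph{frame} $(o,v)$ consists of
\begin{gather*}
|z|=|z|_*/\sigma(T),\qquad \hm_s(z)=s\,\phi(z/s)/\sigma(T),\\
\hF_{s,t}(x,y)=\frac{F_{s,t}(o+sv+x,\,o+tv+y)-(t-s)\mu(v)-\theta\cdot(y-x)}{\sigma(T)} .
\end{gather*}
\end{define}

The function $\hm_s(z)$ is concave and homogeneous in $(s,z)$, and $\hm_s(0)=0$. Lemma \ref{section} and the induction hypothesis become
\begin{gather}
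\hm_s(z)\le s/T-|z|\ \text{ for all }z,\qquad\hm_s(z)\ge-d|z|\ \text{ if }|z|<s/(2dT),\label{cone}\\
\np{\hF_{t,t+s}(x,y)-\hm_s(y-x)}\le(s/T)^a\qquad(s<N).\label{hyp2}
\end{gather}

The lattice is very fine in the new norm. Indeed, let $|z|_2^2=\sigma(T)$. The convexity noted after \eqref{defmu} gives $\hF_{0,T}(0,z)+\hF_{0,T}(0,-z)-2\hF_{0,T}(0,0)\ge-2$. By \eqref{cone} and \eqref{hyp2}, the mean of the left side is at most $6-2|z|$. So $|z|\le4$. Since $\sigma(T)\ge\sqrt b$, for large $b$ we have
\begin{equation}\label{fine}
|z|\le K^{-7}\qquad\text{whenever }|z|_\infty\le1.
\end{equation}

\subsection{Suprema over endpoints}
Let $\mathcal N\ni0$ be a lattice which is cubic for the norm $|\cdot|$, with spacing $K^{-11}/\sqrt d$. The balls of radius $K^{-11}$ about its points cover $\R^d$, and
\begin{equation}\label{net}
\sum_{p\in\mathcal N}e^{-\alpha|p|}\le(CK^{11}/\alpha)^d\qquad(0<\alpha\le1).
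\end{equation}
Let $\hF^*_{s,t}(p,q)$ be the supremum of $\hF_{s,t}(x,y)$ over $|x-p|,|y-q|\le K^{-11}$. From now on $r=\lfloor K^{-10}T\rfloor$.

\begin{lemma}\label{cell}
For all $s<t$, all $p,q$ and all $\lambda\in\R$,
\[
\PP\big(\hF^*_{s,t}(p,q)>\lambda\big)\le4\,\PP\big(\hF_{s-r,t+r}(p,q)>\lambda-1\big).
\]
\end{lemma}

\begin{proof}
On the first event, use the layers between $s$ and $t$ to choose rational $x,y$ in the two balls with $\hF_{s,t}(x,y)>\lambda$. Given those layers, $\hF_{s-r,s}(p,x)$ and $\hF_{t,t+r}(y,q)$ are independent. By \eqref{cone} and \eqref{hyp2}, each exceeds $-1/2$ with probability at least $1/2$. Now use superadditivity.
\end{proof}

\subsection{The regularized model}
The $j$th \emph{slab} consists of layers $(j-1)T+1,\dots,jT$. We allow a second kind of jump, at the ends of the slabs.

\begin{define}
For $1\le k\le K$, set
\begin{align}
G_j(x,y)&=\sup_{x',y'}\big\{\hF_{(j-1)T,jT}(x',y')-K^6|x-x'|-K^6|y-y'|\big\},\label{defG}\\
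\Phi&=\sup\Big\{\sum_{j=1}^kG_j(x_{j-1},x_j):\ x_0=x_k=0\Big\},\label{defPhi}
\end{align}
and let $\Gamma(z)=\sup_{z'}\{\hm_T(z')-K^6|z-z'|\}$.
\end{define}

The functions $G_j$ and $\Gamma$ are $K^6$-Lipschitz in each variable, and $-K^6|z|\le\Gamma(z)\le1-|z|$. Define
\[
X_j=1+|\hF_{(j-1)T,jT}(0,0)|+\sup_{x,y}\big(|G_j(x,y)-\Gamma(y-x)|-K^{-3}(|x|+|y|)\big)_+ .
\]
This variable depends only on slab $j$.

\begin{lemma}\label{Xbound}
We have $\np{X_j}\le C\log K$.
\end{lemma}

\begin{proof}
All estimates are uniform in $o$, so take $j=1$. By homogeneity and $\hm_T\le1$, we have $\hm_{T+2r}(z)\le\Gamma(z)+2K^{-4}|z|+1$. By Lemma \ref{cell} and \eqref{hyp2}, $\np{(\hF^*_{0,T}(p,q)-\hm_{T+2r}(q-p))_+}\le C$. Take a union bound over $p,q\in\mathcal N$, allowing an extra $K^{-4}(|p|+|q|)$ and using \eqref{net}. We obtain $X'$ with $\np{X'}\le C\log K$ such that
\[
\hF_{0,T}(x',y')\le\Gamma(y'-x')+X'+3K^{-4}(|x'|+|y'|)\qquad\text{for all }x',y'.
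\]
Put $D=|x-x'|+|y-y'|$. The number $\Gamma(y'-x')-K^6D$ is at most $\Gamma(y-x)$, and also at most $1-K^6D$. Averaging these bounds with weight $3K^{-10}$ on the second gives
\[
\Gamma(y'-x')-K^6D+3K^{-4}D\le\Gamma(y-x)+3K^{-4}|y-x|+1.
\]
Hence $G_1(x,y)\le\Gamma(y-x)+X'+1+6K^{-4}(|x|+|y|)$.

For the lower bound, choose $z'$ nearly optimal in the definition of $\Gamma(q-p)$, and take $x'=p$, $y'=p+z'$ in \eqref{defG}. Then \eqref{hyp2} gives $\np{(\Gamma(q-p)-G_1(p,q))_+}\le C$. The same union bound and the Lipschitz property extend this to all $x,y$.
\end{proof}

Let $S=\sum_{j\le k}X_j$. A sequence in \eqref{defPhi} with $\max_j|x_j|=R$ has value at most $k-2R+S+2K^{-2}R\le2S-R$. The zero sequence has value at least $-S$. Therefore
\begin{equation}\label{local}
-S\le\Phi\le2S,\qquad\text{and optimal sequences satisfy }\max_j|x_j|\le3S.
\end{equation}
Call slab $j$ \emph{good} if $X_j\le B:=\log^3K$. Let $\Xi$ be the sum of the $X_j$ over the slabs $j\le k$ that are not good. Lemma \ref{Xbound} gives $\E\exp(X_j1_{\{X_j>B\}}/(C\log K))\le1+K^{-2}$ for a suitable $C$. By independence,
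\begin{equation}\label{bad}
\np\Xi\le C\log K,\qquad \PP(\text{slabs }1,\dots,k\text{ are good})\ge1-K^{-9}.
\end{equation}

The following proposition is the source of all the gain over $n^{1/2}$. Its proof is given in Section \ref{s6}.

\begin{prop}\label{key}
If $K$ is large enough in terms of $d$, then for every frame and every $k\le K$ there is a number $\varphi$ such that $\np{\Phi-\varphi}\le\sqrt K/\log^3K$.
\end{prop}

\section{The induction step}\label{s5}
Write
\[
\Delta_s(o,v)=\frac{F_s(o,o+sv)-s\mu(v)}{\sigma(T)},\qquad \varsigma=\frac{\sqrt K}{\log^2K}.
\]
In the frame $(o,v)$ we have $\Delta_s(o,v)=\hF_{0,s}(0,0)$. By \eqref{defmu},
\begin{equation}\label{negmean}
\inf_o\E\Delta_s(o,v)\le0\qquad\text{for all }s,v.
\end{equation}

\subsection{Comparison with the regularized model}
\begin{lemma}\label{sandwich}
For $1\le m\le N$ and $o,v\in\R^d$, there is a number $\varphi$ such that for every $o'\in\R^d$,
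\[
\np{(\Delta_m(o,v)-\varphi)_+}\le\varsigma,\qquad\np{(\varphi-\Delta_{m+2T}(o',v))_+}\le\varsigma.
\]
In particular, $\E\Delta_m(o,v)-\varsigma\le\varphi\le\inf_{o'}\E\Delta_{m+2T}(o',v)+\varsigma$.
\end{lemma}

\begin{proof}
Take $\Phi$ and $\varphi$ from Proposition \ref{key}, in the frame $(o,v)$ and with $k=\lceil m/T\rceil$. We have $\Delta_m(o,v)\le\Phi-\hF_{m,kT}(0,0)$, where the last term is omitted if $m=kT$. This term has norm at most $1$, which proves the first bound.

For the second, choose endpoints $x_j',y_j'$ for the slabs, as in \eqref{defG}, that achieve $\Phi$ up to $1$. Put $y_0'=x_{k+1}'=0$ and $D=\sum_{j=0}^k|x'_{j+1}-y'_j|$. Every one of these points has norm at most $D+\sum_j|y_j'-x_j'|$. Since $\hF_{(j-1)T,jT}\le G_j$, we find as in \eqref{local} that $-S-1\le2S-K^6D/2$. If $S\le K^2$, this gives $D\le8K^{-4}$. If $S>K^2$, then $S\le2\Xi$, and we replace all the $x'_j,y'_j$ by $0$. In both cases
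\begin{equation}\label{short}
D\le8K^{-4},\qquad\sum_{j=1}^k\hF_{(j-1)T,jT}(x_j',y_j')\ge\Phi-1-6\Xi.
\end{equation}

Build a new environment with $m+2T$ layers as follows. Place $\lfloor K^{-3}T\rfloor$ fresh layers before each of the $k$ slabs. Fill the remaining time, which is between $T/2$ and $2T$, with fresh layers. Translate each slab by a deterministic vector of $\Z^d$, so that the origin of its old frame lies within $\ell^\infty$ distance $1$ of the origin of the frame $(o',v)$. The new environment is i.i.d.

Connect the translated points $y_j'$ and $x'_{j+1}$ across the fresh gaps. By \eqref{fine} and \eqref{short}, the displacements in the frame $(o',v)$ have total norm at most $9K^{-4}$. So the lower bound in \eqref{cone} applies to each of them. Conditionally on the slabs, \eqref{hyp2} shows that the total loss in the connections has norm at most $C+kK^{-3a}\le C'$. Thus
\[
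\np{(\Phi-\Delta_{m+2T}(o',v))_+}\le C+6\np\Xi\le C\log K
\]
in this coupling. Proposition \ref{key} gives the second bound.
\end{proof}

\subsection{The mean}
\begin{lemma}\label{mean}
For all $o,v\in\R^d$, we have $\E\Delta_{N-2T}(o,v)\ge-C\varsigma\log K-K^a/8$.
\end{lemma}

\begin{proof}
Work in the frame $(o,v)$. Put $m'=\lfloor(N-2T)/L\rfloor$ and
\[
g(z)=\inf_x\E\hF_{0,m'}(x,x+z).
\]
Then $g$ is finite, and $g\le\hm_{m'}$ by \eqref{negmean}. Let $-Q\le0$ be the value at $0$ of the concave envelope of $g$. We first show that
\begin{equation}\label{Qbound}
Q\le C\varsigma\log K.
\end{equation}
The envelope has a supporting affine function at $0$. Average it with the bound $g(z)\le K-|z|$ from \eqref{cone}, giving the latter weight $1/K$. We obtain $\xi\in\R^d$ with
\begin{equation}\label{gbound}
g(z)\le-Q/2+1+\xi\cdot z-|z|/K\qquad\text{for all }z.
\end{equation}

Let $m=m'-2T$ and $\lambda=m/m'\in[1/2,1]$. Apply Lemma \ref{sandwich} in the direction $v+z/m$. Up to an error whose positive part has norm at most $C\varsigma$, it bounds $\hF_{t,t+m}(x,x+z)$ from above by
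\[
\hm_m(z)+(g-\hm_{m'})(z/\lambda)\le\lambda g(z/\lambda)\le-Q/4+1+\xi\cdot z-|z|/K.
\]
Here we used $\hm_m(z)=\lambda\hm_{m'}(z/\lambda)$, $g\le\hm_{m'}$ and \eqref{gbound}. Put $s=m-2r$. By Lemma \ref{cell}, there is $C_1$ such that for all $t$ and all $p,q\in\mathcal N$,
\[
\E\exp\Big(\frac{\hF^*_{t,t+s}(p,q)-\xi\cdot(q-p)}{C_1\varsigma}\Big)\le2\exp\Big(-\frac{Q/4+|q-p|/K}{C_1\varsigma}\Big).
\]
Now $\hF_{0,js}(0,0)$ is at most the supremum of $\sum_{i\le j}\hF^*_{(i-1)s,is}(p_{i-1},p_i)$ over sequences in $\mathcal N$ with $p_0=p_j=0$. The linear terms telescope, and the summands are independent. By \eqref{net},
\[
\E\exp\big(\hF_{0,js}(0,0)/(C_1\varsigma)\big)\le\big(K^Ce^{-Q/(4C_1\varsigma)}\big)^j.
\]
On the other hand, $\liminf_jj^{-1}\E\hF_{0,js}(0,0)\ge0$ by \eqref{defmu}. Jensen's inequality proves \eqref{Qbound}.

By Carath\'eodory's theorem, there is a convex combination $0=\sum_{i=1}^{d+2}\alpha_iz_i$ with $\sum\alpha_ig(z_i)\ge-Q-1$. For each $i$, concatenate $\lfloor L\alpha_i\rfloor$ segments of duration $m'$ and displacement $z_i$. Let $\beta_i$ be the fractional part of $L\alpha_i$. To end at $0$ at time $N-2T$, we need a last segment with displacement $\sum\beta_iz_i$ and duration
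\[
s'=m'\textstyle\sum\beta_i+(N-2T-Lm')\le(d+3)N/L.
\]
If $s'=0$, all the $\beta_i$ vanish and this segment is absent. Otherwise, concavity and homogeneity give $\hm_{s'}(\sum\beta_iz_i)\ge\sum\beta_i\hm_{m'}(z_i)\ge\sum\beta_ig(z_i)$. By \eqref{hyp2} and \eqref{defL}, the mean value of the last segment is at least $\sum\beta_ig(z_i)-K^a/8$. Adding up the segments gives $\E\Delta_{N-2T}(o,v)\ge-L(Q+1)-K^a/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{layers}]
Lemma \ref{sandwich} with $m=N$, together with \eqref{negmean}, gives $\np{\Delta_N(o,v)_+}\le C\varsigma$. The same lemma with $m=N-2T$, together with Lemma \ref{mean}, gives $\np{\Delta_N(o,v)_-}\le C\varsigma\log K+K^a/4$. Since $\varsigma\log K=2K^a/\log K$, for large $K$ we obtain
\[
\np{\Delta_N(o,v)}\le K^a/2\le(N/T)^a.
\]
This is \eqref{hyp} for $s=N$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s6}

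\subsection{A recursion for the variance}
Let $\PP'$ be the law of the $k$ slabs conditioned on all of them being good. The slabs remain independent under $\PP'$. By \eqref{local} and the definition of $X_j$, changing one slab changes $\Phi$ by at most $2B+12K^{-2}B\le3B$, provided that all slabs are good before and after the change.

Let $C_0\ge1$ be a constant in the Rosenthal inequality for martingale differences \cite[Theorem 2.12]{HH80},
\begin{equation}\label{ros}
\E\Big(\sum D_j\Big)^4\le C_0\Big(\E\Big(\sum\E[D_j^2\mid\mathcal F_{j-1}]\Big)^2+\sum\E D_j^4\Big).
\end{equation}
For a small constant $\delta\in(0,1/2)$, put
\[
J=\lceil9\log_2K\rceil,\qquad\nu=\lceil\delta^{-1}\log(J+1)\rceil,\qquad q=9^\nu,\qquad\rho_i=3B\big((1-\delta)q\big)^{i/2}.
\]

\begin{define}
Property $\mathcal P(i)$ is the following statement. Let $I$ be any interval of $q^i$ slabs, and fix any good configuration of the other slabs. Under $\PP'$ on $I$, the variable $\Phi$ has variance at most $\rho_i^2$ and fourth central moment at most $8C_0\rho_i^4$.
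\end{define}

Property $\mathcal P(0)$ holds by the bound $3B$ above.

\begin{lemma}\label{gain}
There is a constant $\delta>0$ such that, for all large $K$ and all $i\ge0$, $\mathcal P(i)$ implies $\mathcal P(i+1)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
Take the largest $i$ with $q^i\le K^{1/4}$. Since $q\le(\log K)^C$, we have $i\ge c\log K/\log\log K$. So $(1-\delta)^i\le(\log K)^{-100}$ for large $K$. Reveal consecutive intervals of $q^i$ slabs, and then the leftover slabs one at a time. Under $\PP'$ the martingale differences of $\Phi$ are bounded by $3BK^{1/4}$. By $\mathcal P(i)$, their conditional variances sum to at most $9B^2(K(1-\delta)^i+K^{1/4})$. Bernstein's inequality for martingales \cite{Fre75} shows that, under $\PP'$, the norm of $\Phi-\E'\Phi$ is at most $\sqrt K/\log^4K$.

Now sample from $\PP$, and replace each slab that is not good by an independent slab conditioned to be good. The result has law $\PP'$. By \eqref{local}, the replacement changes $\Phi$ by at most $2\Xi+12K^{-2}(KB+\Xi)\le3\Xi+1$. In view of \eqref{bad}, we may take $\varphi=\E'\Phi$.
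\end{proof}

The rest of the section proves Lemma \ref{gain}. Assume $\mathcal P(i)$. Fix an interval $I$ of $q^{i+1}$ slabs and a good configuration outside it. Divide $I$ into $q$ \emph{pieces} of $q^i$ slabs each, and let $f=\Phi/\rho_i$.

By \eqref{ros} and Jensen's inequality, the fourth central moment of $f$ under $\PP'$ is at most $C_0(q^2+8C_0q)\le8C_0(1-\delta)^2q^2$. So only the variance bound is at issue. Suppose, for a contradiction, that
\begin{equation}\label{contra}
\Var'f>(1-\delta)q.
\end{equation}
Below, $o(1)$ denotes a quantity that tends to zero as $\delta\to0$ and $K\to\infty$, uniformly in everything else, and $o_\PP(1)$ is its analogue in probability. We also use a small absolute constant $\eta>0$, chosen in Section \ref{meet} before $\delta$ and $K$.

\subsection{Linearization}
Let $f=\sum_Af_A$ be the Hoeffding decomposition of $f$ under $\PP'$, indexed by sets $A$ of pieces. Thus $f_A$ depends only on the pieces in $A$, and has mean zero in each of them. Put $g_j=f_{\{j\}}$ and $e_j=1-\E'g_j^2$. By $\mathcal P(i)$, we have $\sum_{A\ni j}\E'f_A^2\le1$ for each $j$. Summing over $j$ and subtracting \eqref{contra} gives $\sum_{|A|\ge2}\E'f_A^2\le\delta q$. Consequently
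\begin{equation}\label{linear}
\sum_{j=1}^qe_j\le2\delta q,\qquad\sum_{A\ni j,\ |A|\ge2}\E'f_A^2\le e_j,\qquad\E'g_j^4\le8C_0 .
\end{equation}
The last bound follows from $\mathcal P(i)$ and Jensen's inequality.

Set $g_j=0$ when piece $j$ contains a slab that is not good. From now on the environment in $I$ has the original law $\PP$, which is translation invariant. The $g_j$ are still independent and centered. By \eqref{bad}, their moments are multiplied by a factor in $[1-K^{-9},1]$.

For $z\in\Z^d$, let $\tau_z$ be the spatial translation of the environment that takes $G_j(x,y)$ to $G_j(x+z,y+z)$. By \eqref{fine} we can fix $u\in\Z^d$ with $K^{-6}/2\le|u|\le K^{-6}$. For integers $s\ge0$ put
\[
d_j(s)=\big(\E(g_j-g_j\circ\tau_{su})^2\big)^{1/2}\le2 .
\]
Translation invariance gives $|d_j(s+s')-d_j(s)|\le d_j(s')$. Translating one piece by $u$ changes $\Phi$ by at most $2$, by the Lipschitz property at the two ends of the piece. With \eqref{bad} and the fourth moment bound, this yields
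\[
d_j(1)\le2/\rho_i+CK^{-2}<\eta .
\]
Let $W_j\in[2,\infty]$ be the least $s$ with $d_j(s)\ge\eta$. Then $d_j(s)\le2\eta$ for $s\le W_j$. Define the \emph{class} of piece $j$ by
\[
c_j=\min\{J,\lceil\log_2W_j\rceil\}.
\]

\subsection{Three blocks and one translation}
Different pieces may react to translations of very different sizes. We look for three consecutive blocks of pieces in which the classes have almost the same distribution.

Let $j_*$ be uniform on $\{1,\dots,q\}$. For $0\le l\le\nu$, let $\mathcal D_l$ be the partition of $\{1,\dots,q\}$ into $3^l$ equal intervals. The chain rule for mutual information gives
\[
\sum_{l=0}^{\nu-1}\mathrm I(c_{j_*};\mathcal D_{l+1}\mid\mathcal D_l)\le\log(J+1)\le\delta\nu .
\]
Choose $l<\nu$ and an interval of $\mathcal D_l$ uniformly at random. Consider the sum of two quantities: the average of $e_j$ over the interval, and the mutual information, within the interval, between $c_{j_*}$ and the third that contains $j_*$. By \eqref{linear} and the last display, this sum has mean at most $3\delta$. Fix an interval for which it is at most $3\delta$. Call its thirds the \emph{blocks} $I_1,I_2,I_3$. Each has $M\ge3^\nu$ pieces. By Pinsker's inequality, the empirical laws of the classes in the three blocks differ by $o(1)$ in total variation.

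Let $\omega^1,\omega^2,\omega^3$ be the environments in the blocks, and let $\omega^0$ be the rest of the environment in $I$. Put $Z_l=M^{-1/2}\sum_{j\in I_l}g_j$. By \eqref{linear} and \eqref{bad}, there is a function $Z_0$ of $\omega^0$ with
\begin{equation}\label{expand}
f/\sqrt M=Z_0(\omega^0)+Z_1(\omega^1)+Z_2(\omega^2)+Z_3(\omega^3)+o_\PP(1).
\end{equation}
By Lyapunov's central limit theorem, each of $Z_1,Z_2,Z_3$ is within $o(1)$ of a standard normal variable in Kolmogorov distance.

\begin{lemma}\label{shift}
There is $z\in\Z^d$ such that
\begin{equation}\label{close}
\E(Z_l-Z_l\circ\tau_z)^2\le72\eta^2\qquad(l=1,2,3),
\end{equation}
and at least one of the following holds:
\[
\textup{(a)}\quad\E(Z_2-Z_2\circ\tau_z)^2\ge\eta^4/8,\qquad\qquad\textup{(b)}\quad|z|\ge K^2.
\]
\end{lemma}

\begin{proof}
For $z=su$, the left side of \eqref{close} is the average of $d_j(s)^2$ over $I_l$. Let $c$ be the least integer such that a fraction at least $\eta^2$ of the pieces in $I_2$ have class at most $c$. In each block, the fraction with class less than $c$ is at most $2\eta^2$. If $c_j\ge c$, then $2^{c+1}<4W_j$, so $d_j(s)\le8\eta$ for $s\le2^{c+1}$. Thus \eqref{close} holds for every $s\le2^{c+1}$.

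If $c=J$, then $s=2^J$ gives (b). Otherwise, every piece with $c_j\le c$ has $W_j\le2^c$. For such a piece $d_j(s)+d_j(s+W_j)\ge\eta$ for all $s$. Hence the average of $d_j(s)^2$ over $1\le s\le2^{c+1}$ is at least $\eta^2/8$. These pieces make up a fraction at least $\eta^2$ of $I_2$, so some $s$ in this range gives (a).
\end{proof}

\subsection{Optimal routes meet}\label{meet}
Fix $z$ from Lemma \ref{shift} and write $\tau=\tau_z$. Let $\tilde\omega^2$ be an independent copy of $\omega^2$. Keeping the environment outside the three blocks unchanged, define
\begin{align*}
\Phi_{00}&=\Phi(\omega^1,\omega^2,\omega^3),&\Phi_{10}&=\Phi(\tau\omega^1,\tau\omega^2,\tau\omega^3),\\
\Phi_{01}&=\Phi(\omega^1,\tilde\omega^2,\omega^3),&\Phi_{11}&=\Phi(\tau\omega^1,\tau\tilde\omega^2,\tau\omega^3).
\end{align*}
The four configurations have the same law, so \eqref{expand} applies to each of them.

A \emph{route} is a choice of all the points in the nested suprema \eqref{defPhi}, \eqref{defG}, \eqref{defF} and \eqref{defw}. Its value consists of deterministic terms and one term $H_j(p,p')/\sigma(T)$ for each layer. We regard a route for $\Phi_{10}$ or $\Phi_{11}$ as a route in the untranslated environment. It then makes a free displacement by $z$ on entering $I_1$, and by $-z$ on leaving $I_3$.

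Choose measurably routes $\pi_{00}$ and $\pi_{11}$ whose values are within $1$ of $\Phi_{00}$ and $\Phi_{11}$. Each has a witness set in each layer. For $l\in\{1,3\}$, let $\mathcal M_l$ be the event that their witness sets intersect in some layer of $I_l$. There are at most $2b^{1/4}$ layers, and $\sigma(T)\ge\sqrt b$. So the errors in Lemma \ref{witness}, summed over all layers and divided by $\sigma(T)$, are less than $1$.

\begin{lemma}\label{meeting}
If $\eta$ is a sufficiently small absolute constant, then for every event $\mathcal V$ determined by $(\omega^2,\tilde\omega^2)$,
\[
\PP(\mathcal V\cap\mathcal M_1\cap\mathcal M_3)\ge\PP(\mathcal V)/100-o(1).
\]
\end{lemma}

\begin{proof}
Let $t_0<t_1$ be the points at which the standard normal upper tail equals $1/4$ and $1/5$, respectively. For $l\in\{1,3\}$ set
\[
\mathcal U_l=\{Z_l(\omega^l)\ge t_1,\ Z_l(\tau\omega^l)\ge t_1\},\qquad p_l=\PP(\mathcal U_l).
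\]
By \eqref{close}, Chebyshev's inequality and the normal approximation, $p_l\ge3/16$ when $\eta$ is small. This fixes $\eta$.

Condition on everything except $\omega^1$, and consider the events
\begin{align*}
\mathcal A&=\big\{\Phi_{00}\ge\rho_i\sqrt M\,\big(Z_0+t_0+Z_2(\omega^2)+Z_3(\omega^3)\big)\big\},\\
\mathcal B&=\big\{\Phi_{11}\ge\rho_i\sqrt M\,\big(Z_0+t_0+Z_2(\tau\tilde\omega^2)+Z_3(\tau\omega^3)\big)\big\}.
\end{align*}
The thresholds do not depend on $\omega^1$. By \eqref{expand}, each event has conditional probability $1/4+o_\PP(1)$.

On $\mathcal U_1$, outside an event of probability $o(1)$, both inequalities hold with a margin of at least $2$. By Lemma \ref{witness}(i), the weights on the witness sets of $\pi_{00}$ in $I_1$ then guarantee $\mathcal A$. Likewise the weights on those of $\pi_{11}$ guarantee $\mathcal B$. If $\mathcal M_1$ fails, these two finite sets are disjoint, so $\mathcal A\,\square\,\mathcal B$ occurs. Since $\mathcal V$ and $\mathcal U_3$ do not depend on $\omega^1$, Theorem \ref{BKR} gives
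\[
\PP(\mathcal V\cap\mathcal U_1\cap\mathcal U_3\setminus\mathcal M_1)\le\PP(\mathcal V)\,p_3/16+o(1).
\]
The same bound holds with the indices $1$ and $3$ exchanged. The events $\mathcal V,\mathcal U_1,\mathcal U_3$ are independent. Therefore
\[
\PP(\mathcal V\cap\mathcal M_1\cap\mathcal M_3)\ge\PP(\mathcal V)\Big(\big(p_1-\tfrac1{16}\big)\big(p_3-\tfrac1{16}\big)-\tfrac1{256}\Big)-o(1).
\]
The factor in parentheses is at least $3/256$.
\end{proof}

\subsection{Exchanging routes}
Suppose that the witness sets of two routes intersect in a layer. Form a new route by following the first up to the lattice point where it enters that layer, and the second from the lattice point where it leaves. Form another with the roles reversed. The sum of the deterministic terms is unchanged. By Lemma \ref{witness}(ii), the sum of the two values falls by less than $1$.

\begin{proof}[Proof of Lemma \ref{gain}]
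We reach a contradiction in each case of Lemma \ref{shift}.

\textbf{Case (a).} On $\mathcal M_1\cap\mathcal M_3$, exchange $\pi_{00}$ and $\pi_{11}$ in a layer of $I_1$, and again in a layer of $I_3$. One of the new routes has no free displacement and crosses $I_2$ in $\tilde\omega^2$. It is a route for $\Phi_{01}$. The other has both free displacements and crosses $I_2$ in $\omega^2$. It is a route for $\Phi_{10}$. Hence
\begin{equation}\label{quad}
\Phi_{00}+\Phi_{11}-\Phi_{01}-\Phi_{10}\le4\qquad\text{on }\mathcal M_1\cap\mathcal M_3.
\end{equation}
By \eqref{expand}, the left side equals $\rho_i\sqrt M\,(Y+o_\PP(1))$, where
\[
Y=\big(Z_2(\omega^2)-Z_2(\tau\omega^2)\big)-\big(Z_2(\tilde\omega^2)-Z_2(\tau\tilde\omega^2)\big).
\]
The variable $\sqrt M\,Y$ is a sum of $M$ independent centered terms with bounded fourth moments, and $\Var Y\ge\eta^4/4$. By the central limit theorem, $\mathcal V=\{Y\ge\eta^2/4\}$ has probability at least $1/4$. Since $\rho_i\sqrt M\to\infty$, \eqref{quad} forces $\PP(\mathcal V\cap\mathcal M_1\cap\mathcal M_3)=o(1)$. This contradicts Lemma \ref{meeting}.

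\textbf{Case (b).} Apply Lemma \ref{meeting} with $\mathcal V$ the whole space. With \eqref{bad}, it shows that with positive probability $\mathcal M_1$ holds and all slabs in all four configurations are good. On this event $\Phi_{00},\Phi_{11}\ge-KB$ by \eqref{local}. Exchange $\pi_{00}$ and $\pi_{11}$ once, in a layer of $I_1$. One of the new routes has value at least $-KB-2$.

This route lies in an untranslated good configuration. It starts and ends at $0$, and makes exactly one free displacement, by $\pm z$. Let $R$ be the largest norm of its positions at the ends of the slabs. Then $R\ge|z|/2\ge K^2/2$, and its displacements across the slabs have total norm at least $R$. By the definition of $X_j$, its value is at most
\[
K-R+KB+2K^{-2}R\le2KB-K^2/4.
\]
This is less than $-KB-2$ for large $K$, a contradiction.

Thus \eqref{contra} is impossible once $\delta$ is small and $K$ is large. This proves Lemma \ref{gain}, and with it Proposition \ref{key}.
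\end{proof}

\end{document}
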